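\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newcommand{\IH}{\mathbb H}
\newcommand{\IR}{\mathbb R}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\drm}{\mathrm d}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fw}{\mathfrak w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bfseries Mobility edge for the Anderson Hamiltonian\\ on the hyperbolic plane}
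\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the Anderson Hamiltonian $H=-\Delta+\gamma\xi$ with white noise potential on the hyperbolic plane and prove that it has a metal--insulator transition. Given $0<E_1<E_2$ and $\gamma$ small enough, its spectrum is pure point below $-E_1$ and purely absolutely continuous in $[E_1,E_2]$. In the weak coupling limit, the mobility edge is therefore at $0$, strictly below the spectrum of the Laplacian.
\end{abstract}

{\footnotesize\textbf{MSC 2020 --} 35J10; 60H25; 58J50; 82B44}

\tableofcontents

\section*{Introduction}

The Anderson Hamiltonian is the Schr\"odinger operator whose potential is a white noise $\xi$. Beyond dimension one it has to be renormalised. This was done by Allez and Chouk \cite{AC} on the two-dimensional torus, and by Labb\'e \cite{Lab} and Gubinelli, Ugurcan and Zachhuber \cite{GUZ} up to dimension three. Mouzard \cite{Mou} constructed the operator on compact surfaces and proved a Weyl law, which opened the study of its relation with the geometry; see also \cite{BDM}. Approaches based on quadratic forms are given in \cite{MvZ,MO}, and Hsu and Labb\'e \cite{HsL} treat $\IR^2$ and $\IR^3$.

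As recalled in \cite{Mou}, the question behind these constructions is that of Anderson \cite{And}: are the states localised or extended, and at which energy does one regime give way to the other? On the line, Dumaz and Labb\'e \cite{DL} proved that all states are localised. We know of no space on which the operator with a stationary white noise potential has been shown to have absolutely continuous spectrum.

Extended states are best understood for discrete models on trees. Klein \cite{Kl} proved their existence at weak disorder. Aizenman \cite{Ai} proved localisation outside the $\ell^1$ spectrum of the free operator, and Aizenman and Warzel \cite{AW} discovered that rare resonances produce extended states up to that threshold. For trees of large degree, see Aggarwal and Lopatto \cite{AL}. These works rely on the recursion satisfied by the Green function of a tree. Becker and Oltman \cite{BO} recently carried the resonance mechanism to a hyperbolic lattice. For bounded potentials they obtain absolutely continuous spectrum on a set of positive measure, and on intervals for laws close to a Cauchy law. On $\mathbb Z^d$ with uniform potentials, the preprints \cite{OA3,OA2} announce absolutely continuous spectrum at weak disorder for $d\ge3$ and pure point spectrum for $d=2$.

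In this work we answer the question at weak coupling on a two-dimensional manifold, the hyperbolic plane $\IH$ of curvature $-1$. Both phases occur, each is pure, and we find where they meet. As far as we know, a mobility edge had not been located before for a homogeneous random potential on a manifold.

\bigskip
{\noindent\large\textbf{Main results}}
\medskip

Let $L=-\Delta$ on $L^2(\IH)$, whose spectrum is $[\frac14,\infty)$, and fix an origin $o\in\IH$. Let $\xi_n$ be the mollified noise and $c_n$ the logarithmically divergent constants of Section \ref{sec:ren}. The following statement gathers Propositions \ref{sa} and \ref{spec} and Theorems \ref{pp} and \ref{ac}.

\begin{theorem*}
For $\gamma>0$, the operators $L+\gamma\xi_n+c_n$ converge almost surely in the strong resolvent sense to a self-adjoint operator $H$ with spectrum $\IR$. For any $0<E_1<E_2$, there exist $\gamma_0,\alpha>0$ such that for each $\gamma\in(0,\gamma_0)$ the following holds almost surely.
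\begin{itemize}
\item The spectrum of $H$ in $(-\infty,-E_1]$ is pure point, and the corresponding eigenfunctions satisfy $\int_\IH e^{\alpha d(o,\cdot)}|\psi|<\infty$.
\item The spectrum of $H$ in $[E_1,E_2]$ is purely absolutely continuous.
\end{itemize}
\end{theorem*}

Another convention for the finite part of $c_n$ shifts the energy by $O(\gamma^2)$ and does not affect the statement. The spectrum in $(0,\frac14)$ is created by the noise, yet it is extended, as in \cite{AW}. By scaling, the theorem also describes $L+\xi$ on a plane of large negative curvature. For a fixed $\gamma$, we do not treat a small window around $0$, nor arbitrarily high energies.

The operator $\one_B\one_{[E_1,E_2]}(H)$ is compact for any ball $B$ by Lemma \ref{local}. The Riemann--Lebesgue lemma and the expansion in eigenfunctions thus give the behaviour of the Schr\"odinger equation with multiplicative white noise.

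\begin{corollary*}
Let $u(t)=e^{-itH}u_0$ with $\gamma<\gamma_0$. If $u_0$ has spectral support in $(-\infty,-E_1]$, its orbit is precompact in $L^2$. If it has spectral support in $[E_1,E_2]$, then $\|u(t)\|_{L^2(B)}\to0$ as $t\to\pm\infty$ for every ball $B$.
\end{corollary*}

\bigskip
{\noindent\large\textbf{Organisation of the paper}}
\medskip

The first section contains the tools on waves and on stationary fields, and the second one the construction and spectral analysis of $H$. Appendix \ref{app:dec} proves a decoupling estimate and Appendix \ref{app:gr} the lemma that gives purity of the absolutely continuous spectrum.

Delocalisation comes from two incompatible bounds on the tail of $U$, the norm of $\one_B(H-z)^{-1}$ divided by its typical size. If the Green function is real at the energy $E$, local resonances force $\IP(U>T)\gtrsim e^{-C/\gamma^2}T^{-1}$. On the other hand, for $E>0$ the $L^p$ mass of a wave grows towards the boundary of $\IH$ for some $p>1$, and we deduce $\IP(U>T)\lesssim T^{-p}$. The use of resonances is due to \cite{AW}, and \cite{BO} confronts them with a Poincar\'e inequality for the environment.

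The bound $T^{-p}$ is the new step, and it requires neither Lyapunov exponents nor an average over the energy. It has two ingredients. The first is a reverse H\"older inequality for functions of a white noise, inspired by the entropy support maps of Fr\k{a}czyk \cite{Fr}. The second deals with the regions where the noise is large: up to a negligible probability they are $L^2$ potentials, and no such potential can trap a wave of positive energy in $L^p$.

\section{Waves on the hyperbolic plane}

\subsection{Geometric framework}\label{sec:geo}

Fix a discrete torsion-free group $\Gamma$ of isometries of $\IH$ with compact quotient. We identify $g\in\Gamma$ with the point $go$ and set $|g|=d(o,g)$, so that $\#\{|g|\le r\}\lesssim e^r$. Let $B_g(r)$ be the open ball of centre $g$ and radius $r$. Fix $\rho\ge1$ such that the balls $B_g:=B_g(\rho)$ cover $\IH$, and write $\one_g=\one_{B_g}$ and $\|u\|_g=\|u\|_{L^2(B_g)}$. Norms without index are $L^2$ norms or operator norms.

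A white noise has a $\Gamma$-invariant and ergodic law. Hence an equivariant family $F(g,h)$ of functions of the noise, nonnegative or with absolutely summable expectations, satisfies the mass transport identity $\sum_h\IE F(o,h)=\sum_g\IE F(g,o)$, see \cite{BLPS}.

When working near an energy $E_0>0$, we fix $\nu$ and $p$ such that
\begin{equation}\label{nup}
0<\nu<\tfrac12-\sqrt{(\tfrac14-E_0)_+},\qquad 1<p<2,\qquad \frac\nu2+\frac1p>1.
\end{equation}
This is possible exactly when $E_0$ is positive. Given $\zeta\in\partial\IH$, choose half-plane coordinates $(x,y)$ with $\zeta$ at infinity, so that $L=-y^2(\partial_x^2+\partial_y^2)$ and the area is $y^{-2}\drm x\drm y$. For $j\ge1$ set
$$
\sx=\frac{x_h-x_g}{y_g},\qquad \sy=\frac{y_h}{y_g},\qquad k_j^\zeta(g,h)=\sy^\nu\big(1+|\sx|+\sy\big)^{-j}\in(0,1].
$$
The quantities $\sy$ and $k^\zeta_j$ do not depend on the coordinates. They are continuous in $\zeta$ and invariant when an isometry acts on $(\zeta,g,h)$.

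\begin{lemma}\label{schur}
Let $\beta\ge0$, $j\ge2\beta+8$ and $K=(k_j^\zeta)^{1/2}\max(1,\sy)^\beta$. There is a constant $C$ independent of $\zeta$ such that, for any nonnegative family $(a_h)$,
$$
\Big(\sum_hK(g,h)a_h\Big)^p\le C\sum_hK(g,h)\sy^{\frac1p-1}a_h^p\qquad\text{and}\qquad\sum_gK(g,h)\sy^{\frac1p-1}\le C.
$$
In particular, $K$ is bounded on $\ell^p(\Gamma)$.
\end{lemma}

\begin{proof}
By Jensen's inequality, the first bound follows from $\sum_hK\sy^{1/p}\le C$. Moving $g$ or $h$ by a distance at most $1$ changes $K$ and $\sy$ by bounded factors, so sums are bounded by integrals. The area is $\sy^{-2}\drm\sx\drm\sy$ in the variable $h$ and $\sy^{-1}\drm\sx\drm\sy$ in the variable $g$. Both sums are therefore bounded by a multiple of
$$
\iint\sy^{\frac\nu2+\frac1p-2}\max(1,\sy)^\beta(1+|\sx|+\sy)^{-\frac j2}\,\drm\sx\drm\sy,
$$
which is finite by \eqref{nup}.
\end{proof}

\subsection{Local estimates}

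An enhanced potential is a real triple $\Xi=(X,b,q)$, where $X$ is a locally $\frac12$-H\"older function, $b$ a continuous vector field and $q$ a continuous function. For a ball $B$ set
$$
\|\Xi\|_B=\|X\|_{C^{1/2}(B)}+\|b\|_{L^\infty(B)}+\|q\|_{L^\infty(B)},\qquad\fc(B)=e^{\|X\|_{L^\infty(B)}}\big(1+\|\Xi\|_B\big).
$$
We say that $Hu=f$ in an open set $O$ if $v=e^{-X}u$ belongs to $H^1_\loc(O)$ and
\begin{equation}\label{form}
\int\Big(e^{2X}\nabla v\cdot\nabla\varphi+b\cdot\nabla(v\varphi)+qv\varphi\Big)=\int fe^X\varphi
\end{equation}
for all $\varphi\in H^1$ with compact support in $O$. The case $\Xi=0$ gives $H=L$. Throughout, $W$ is a real function in $L^2(\IH)$.

\begin{lemma}\label{local}
There is an absolute exponent $m\ge1$ with the following property. Let $B\Subset B'$ be concentric balls, let $(H+W-z)u=f$ in $B'$ and put
$$
\mathsf C=C\big[\fc(B')(1+\|W\|+(\Re z)_+)\big]^m,
$$
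where $C$ is large enough and depends only on the radii.
\begin{itemize}
\item[(i)] We have $\|e^{-X}u\|_{H^1(B)}+(\Re z)_-^{1/2}\|u\|_{L^2(B)}\le\mathsf C\big(\|u\|_{L^2(B')}+\|f\|_{L^2(B')}\big)$.
\item[(ii)] If $W=0$, the same bound holds for $\|u\|_{L^\infty(B)}$. Consequently, if $S,F$ are bounded operators with values in $L^2(B')$ and $(H-z)S=F$ in $B'$, then $\|\one_BS\|_\HS\le\mathsf C(\|S\|+\|F\|)$.
\item[(iii)] If $f=0$, $z$ is real and $W$ is bounded, then $u$ is continuous, and $u=0$ as soon as it vanishes on a nonempty open subset of $B'$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take $\varphi=\theta^2\bar v$ with a cutoff $\theta$. The real part of the equation reads
$$
\int e^{2X}|\nabla(\theta v)|^2-\Re z\,\|\theta u\|^2=\int\Big(|\nabla\theta|^2|u|^2-b\cdot\nabla|\theta v|^2-(q+e^{2X}W)|\theta v|^2+\theta^2\Re(f\bar u)\Big).
$$
We conclude with Young's inequality and $\|\theta v\|_{L^4}^2\lesssim\|\theta v\|\|\theta v\|_{H^1}$.

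For (ii), test against $\varphi\bar v(|v|^2+\delta)^{-1/2}$ with $\varphi\ge0$ and let $\delta\to0$. This gives Kato's inequality $H|u|\le(\Re z)_+|u|+|f|$. Consider a disc whose radius is a suitable negative power of $\fc(B')(1+(\Re z)_+)$, rescale it to unit size and divide the inequality by the value of $e^{2X}$ at the centre. The ellipticity and the coefficients are then bounded by absolute constants, and the local bound for subsolutions \cite[Theorem 8.17]{GT} applies. Finally, a bounded operator with values in $L^\infty(B)$ is Hilbert--Schmidt with values in $L^2(B)$.

Statement (iii) holds for any real uniformly elliptic equation in divergence form with bounded measurable coefficients in a planar domain. See \cite[Theorem 8.24]{GT} for continuity and \cite{Al} for unique continuation.
\end{proof}

\begin{lemma}\label{comp}
Let $(H_n+W_n-z_n)u_n=f_n$ in $O$, with $\|\Xi_n\|_B\to0$ for all $B\Subset O$. Assume that $z_n\to z$, that $W_n\rightharpoonup W$ in $L^2$, that $f_n\rightharpoonup f$ in $L^2_\loc(O)$ and that $(u_n)$ is bounded in $L^2_\loc(O)$. Then a subsequence of $(u_n)$ converges in $L^2_\loc(O)$ to a solution of $(L+W-z)u=f$.
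\end{lemma}

\begin{proof}
By Lemma \ref{local}, a subsequence of $e^{-X_n}u_n$ converges weakly in $H^1_\loc$ and strongly in $L^2_\loc$. This is enough to pass to the limit in \eqref{form} for smooth $\varphi$.
\end{proof}

\subsection{Propagation to the boundary}

We first show that a wave of positive energy cannot be small far from a given boundary point.

\begin{lemma}\label{liou1}
If $(L-E_0)u=0$ in $\IH$ and $\sum_hk_j^\zeta(o,h)\|u\|_h<\infty$ for some $j$ and $\zeta$, then $u=0$.
\end{lemma}

\begin{proof}
Take coordinates with $\zeta$ at infinity and $o=(0,1)$. By interior regularity, $|u|+|\nabla u|$ is integrable against $y^\nu(1+|x|+y)^{-j}$. Let $f_1\in C_c^\infty(\IR)$ and $f_2\in C_c^\infty(0,\infty)$. For $\omega\in\mathbb C$, let $F(\omega,y)$ be the solution of $-y^2(\partial_y^2-\omega^2)F-E_0F=f_2$ that vanishes for large $y$. In the variable $t=-\log y$, this is the damped oscillator
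$$
\ddot F+\dot F+E_0F=\omega^2e^{-2t}F-f_2.
$$
The roots of $\lambda^2+\lambda+E_0$ have real part less than $-\nu$. Gronwall's lemma gives $|F|+|\dot F|\lesssim y^\nu$, locally uniformly in $\omega$. Since $F$ is entire in $\omega$, its derivatives in $\omega$ obey the same bound. Hence $\varphi(x,y)=\int e^{ix\omega}f_1(\omega)F(\omega,y)\drm\omega$ satisfies
$$
(L-E_0)\varphi=\check f_1(x)f_2(y),\qquad|\varphi|+|\nabla\varphi|\lesssim y^\nu(1+|x|+y)^{-j},
$$
where $\check f_1(x)=\int e^{ix\omega}f_1(\omega)\drm\omega$. Green's formula with radial cutoffs gives $\int_\IH u\check f_1f_2=0$. The tempered function $x\mapsto\int u(x,y)f_2(y)y^{-2}\drm y$ thus has zero Fourier transform for every $f_2$, and $u=0$.
\end{proof}

\begin{proposition}\label{transp}
For any $j\ge1$ and $\eps>0$, there exist $R,\delta>0$ such that the following holds. If $\|\Xi\|_{B_g(R)}$, $\|W\|_{L^2(B_g(R))}$ and $|z-E_0|$ are at most $\delta$ and $(H+W-z)u=f$ in $\IH$, then for every $\zeta$
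$$
\|u\|_g\le\eps\sum_{d(g,h)\le R}k_j^\zeta(g,h)\|u\|_h+\delta^{-1}\|f\|_{L^2(B_g(R))}.
$$
\end{proposition}

\begin{proof}
We may take $g=o$. Otherwise there are counterexamples with $R=n$, $\delta=1/n$, $\|u_n\|_o=1$ and, along a subsequence, $\zeta_n\to\zeta$. Then $(u_n)$ is bounded and $f_n\to0$ in $L^2_\loc$. Lemma \ref{comp} and Fatou's lemma give a solution of $(L-E_0)u=0$ with $\|u\|_o=1$ and $\sum_hk_j^\zeta(o,h)\|u\|_h\le1/\eps$. This contradicts Lemma \ref{liou1}.
\end{proof}

The next result requires no smallness of $W$. It is a unique continuation property at infinity, in the spirit of Mazzeo \cite{Ma}.

\begin{lemma}\label{liou2}
If $W\in L^2(\IH)$, $(L+W-E_0)u=0$ in $\IH$ and $\sum_h\|u\|_h^p<\infty$, then $u=0$.
\end{lemma}

\begin{proof}
Fix half-plane coordinates, $\beta\ge1$ and $j=2\beta+8$. For any $\eps$, Proposition \ref{transp} applies at all but finitely many $g$. The bounded weight $w_g=\min(y_g^{-\beta},n)$ satisfies $w_g\le\max(1,\sy)^\beta w_h$. For $\eps$ small, Lemma \ref{schur} shows that $a_g=w_g\|u\|_g$ satisfies $\|a\|_{\ell^p}\le\frac12\|a\|_{\ell^p}+C$ with $C$ independent of $n$. Hence $y_g^{-\beta}\|u\|_g$ belongs to $\ell^p\subset\ell^2$. Moreover $\|u\|_{H^2(B_g)}\lesssim\|u\|_{L^2(B_g(2\rho))}$ uniformly in $g$, since locally we have successively $u\in H^1$, $Wu\in L^{3/2}$, $u\in L^\infty$ and $Wu\in L^2$. Thus $y^{-\beta}u\in H^2(\IH)$ for every $\beta\ge1$.

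The operator $D=y\partial_y-\frac12$ is skew-symmetric and $\Delta+\frac14=y^2\partial_x^2+D^2$. Therefore
$$
P:=y^{-\beta}\big(\Delta+\tfrac14\big)y^\beta=S+2\beta D,\qquad S=\Delta+\tfrac14+\beta^2,\qquad[S,D]=-2y^2\partial_x^2.
$$
For $v\in C_c^\infty$, and by density for $v\in H^2(\IH)$, we get
\begin{align*}
\|Pv\|^2&=\|Sv\|^2+4\beta^2\|Dv\|^2+4\beta\|y\partial_xv\|^2,\\
\beta^2\|v\|^2&=\langle v,Sv\rangle+\|Dv\|^2+\|y\partial_xv\|^2\le\|Pv\|\|v\|+(4\beta)^{-1}\|Pv\|^2.
\end{align*}
It follows that $\|v\|\lesssim\beta^{-3/2}\|Pv\|$ and $\|(L+1)v\|\lesssim\beta^{1/2}\|Pv\|$. Agmon's inequality $\|v\|_{L^\infty}^2\lesssim\|v\|\|(L+1)v\|$ then gives $\|v\|_{L^\infty}\lesssim\beta^{-1/2}\|Pv\|$. For $v=y^{-\beta}u$ we have $Pv=(W+\frac14-E_0)v$, so $\|Pv\|\le C\beta^{-1/2}\|Pv\|$ with $C$ independent of $\beta$. Taking $\beta$ large yields $v=0$.
\end{proof}

\begin{proposition}\label{rad}
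For any $M,\eps>0$, there exist $R,\delta>0$ such that the following holds. Assume that $\|W\|\le M$ and that $\|\Xi\|_{B_g(R)}$, $|z-E_0|$ and $\|f\|$ are at most $\delta$. If $(H+W-z)u=f$ in $\IH$ and $\|u\|_g=1$, then
$$
\sum_{d(g,h)\le R}\min\big(\|u\|_h^p,\|u\|_h^{p/2}\big)\ge\frac1\eps.
$$
\end{proposition}

\begin{proof}
Otherwise take counterexamples with $g=o$, $R=n$, $\delta=1/n$ and $W_n\rightharpoonup W$. Lemma \ref{comp} gives a solution of $(L+W-E_0)u=0$ with $\|u\|_o=1$ for which the sum over all $h$ is finite. Then $\sum_h\|u\|_h^p<\infty$, against Lemma \ref{liou2}.
\end{proof}

At negative energies, the corresponding inequality has a summable kernel.

\begin{proposition}\label{neg}
Let $\sigma>1$ with $\sigma(\sigma-1)<E_1$. For any $\eps>0$, there exist $R,\delta>0$ such that the following holds. If $\|\Xi\|_{B_g(R)}\le\delta$, $\Re z\le-E_1$, $|\Im z|\le1$ and $(H-z)u=f$ in $\IH$, then
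$$
\|u\|_g\le\eps\sum_{d(g,h)\le R}e^{-\sigma d(g,h)}\|u\|_h+\delta^{-1}\|f\|_{L^2(B_g(R))}.
$$
\end{proposition}

\begin{proof}
Take counterexamples as in Proposition \ref{transp}. Lemma \ref{local}(i) shows that $(z_n)$ is bounded. In the limit we get $u\ne0$ with $(L-z)u=0$ and $\int\omega|u|<\infty$, where $\omega=(\cosh d(o,\cdot))^{-\sigma}$. We have $\Delta\omega\le\sigma(\sigma-1)\omega$, while Kato's inequality gives $\Delta|u|\ge E_1|u|$. Integrating by parts with radial cutoffs, we find $E_1\int\omega|u|\le\sigma(\sigma-1)\int\omega|u|$, a contradiction.
\end{proof}

\subsection{A reverse H\"older inequality}

Let $\kappa^\zeta(g,h)\ge0$ be a $\Gamma$-invariant function of $(\zeta,g,h)$ such that
\begin{equation}\label{kappa}
\kappa^\zeta(g,h)=0\quad\text{if }d(g,h)>R,\qquad\sum_g\kappa^\zeta(g,h)\le\frac14.
\end{equation}
A nonnegative summable family with $\phi_g\le\sum_h\kappa^\zeta(g,h)\phi_h$ vanishes. This fails for stationary fields, since no boundary point can be chosen equivariantly. However, the large values of a function of white noise do behave like a summable family. A rare event is caused by the noise in some region, and this region selects a direction on which neighbouring points agree. Fr\k{a}czyk \cite{Fr} locates the region through entropy for Bernoulli shifts. We use the drift of F\"ollmer \cite{Fo}.

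\begin{proposition}\label{rh}
Let $\phi_g=\phi(g^{-1}\xi)$ with $\phi\ge0$ bounded and measurable, and let $\psi\ge0$ be a random variable. Assume that almost surely $\phi_o\le\sum_h\kappa^\zeta(o,h)\phi_h+\psi$ for all $\zeta$. Then
$$
\IE\phi\le C_R\big(\IE\sqrt\phi\big)^2+4\,\IE\psi,
$$
where $C_R$ depends only on $R$ and $\Gamma$.
\end{proposition}

\begin{proof}
By homogeneity, assume $\IE\phi=1$. Set $Z=1+\sum_he^{-2|h|}$ and $F_g=Z^{-1}\big(1+\sum_he^{-2d(g,h)}\phi_h\big)$. Then $F_g$ is a probability density, bounded above and below, with $\phi_g\le ZF_g$ and $F_h\le e^{2d(g,h)}F_g$.

Realise $\xi$ as the value at time $1$ of a cylindrical Brownian motion $\mathsf B$ on $L^2(\IH)$. By the martingale representation theorem,
$$
F_g=\exp\Big(\int_0^1\langle v_g,\drm\mathsf B\rangle-\frac12\|v_g\|^2\Big)
$$
for an adapted process $v_g$ with $\IE\|v_g\|^2<\infty$, the norm being that of $L^2([0,1]\times\IH)$. We take for $v_g$ the translate of $v_o$. Under $F_h\IP$, the process $\widetilde{\mathsf B}=\mathsf B-\int_0^\cdot v_h$ is a Brownian motion and
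$$
\log\frac{F_h}{F_g}=\int_0^1\langle v_h-v_g,\drm\widetilde{\mathsf B}\rangle+\frac12\|v_h-v_g\|^2.
$$
Hence $\IE\big[F_h\|v_h-v_g\|^2\big]\le4d(g,h)$.

Fix a fundamental domain $Q$ of $\Gamma$, a point $\zeta_0\in\partial\IH$ and $\lambda>0$. Define equivariant random measures on $\partial\IH$ by
$$
w_g=\frac{v_g}{\max(\|v_g\|,\lambda)},\qquad\pi_g=\sum_{l\in\Gamma}\|w_g\|^2_{L^2([0,1]\times lQ)}\,\delta_{l\zeta_0}.
$$
The mass of $\pi_g$ is at most $1$, with equality if $\|v_g\|\ge\lambda$. In total variation, $\|\pi_g-\pi_h\|\le2\|w_g-w_h\|\le2\lambda^{-1}\|v_g-v_h\|$. We can thus fix $\lambda=\lambda(R)$ such that
$$
\sum_{|h|\le R}\IE\big[\phi_h\|\pi_o-\pi_h\|\big]\le\sum_{|h|\le R}\frac{4Z\sqrt R}\lambda\le\frac14.
$$
Integrate the hypothesis against $\pi_o$, replace $\pi_o$ by $\pi_h$ in the term of index $h$ and use mass transport. This gives
$$
\IE\big[\phi_o\one_{\|v_o\|\ge\lambda}\big]\le\IE\Big[\phi_o\int\sum_g\kappa^\zeta(g,o)\pi_o(\drm\zeta)\Big]+\frac14+\IE\psi\le\frac12+\IE\psi.
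$$
On the other hand, $F_o^2e^{-\|v_o\|^2}$ is a stochastic exponential, so $\IE[\phi_o^2\one_{\|v_o\|<\lambda}]\le Z^2e^{\lambda^2}$. By H\"older's inequality, $\IE[\phi_o\one_{\|v_o\|<\lambda}]\le(Z^2e^{\lambda^2})^{1/3}(\IE\sqrt\phi)^{2/3}$. Either this quantity or $\IE\psi$ is at least $\frac14$, which proves the result.
\end{proof}

\section{The Anderson Hamiltonian}

We construct $H$ in Sections \ref{sec:ren} and \ref{sec:sa} and collect averaging estimates in Section \ref{sec:av}. Negative energies are treated in Section \ref{sec:loc} and positive energies in Sections \ref{sec:tail} and \ref{sec:ac}.

\subsection{Renormalisation}\label{sec:ren}

We use the exponential change of unknown of \cite{HL,MvZ,MO}. Let $\mathsf K$ be the operator whose kernel is the Green function of $L$ times a smooth radial cutoff, equal to $1$ near the diagonal and supported in $\{d\le1\}$. Then $L\mathsf K=\mathrm{Id}-\mathsf S$, where $\mathsf S$ has a smooth kernel supported in $\{d\le1\}$. Let $\xi_n$ be the convolution of $\xi$ with a smooth radial mollifier at scale $2^{-n}$ and set
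$$
X_n=-\gamma\mathsf K\xi_n,\qquad c_n=\IE|\nabla X_n|^2,\qquad Y_n=\gamma\mathsf S\xi_n-|\nabla X_n|^2+c_n.
$$
By homogeneity, $c_n$ is a constant. For $u=e^{X_n}v$ we have
$$
\int(L+\gamma\xi_n+c_n)u\;e^{X_n}\varphi=\int e^{2X_n}\big(\nabla v\cdot\nabla\varphi+Y_nv\varphi\big).
$$
This is \eqref{form} for $\Xi_n=\big(X_n,\nabla\mathsf K(e^{2X_n}Y_n),\mathsf S(e^{2X_n}Y_n)\big)$.

The pair $(X_n,Y_n)$ converges in $C^{3/4}_\loc\times C^{-1/4}_\loc$, almost surely and with all moments. This is the usual Wick renormalisation, see \cite{HL} and, for surfaces, \cite{Mou,BDM}. Its proof is local, and rests on hypercontractivity and the logarithmic bound on the covariance of $\nabla X_n$. By Young's product theorem and the Schauder estimate, $\Xi_n$ converges locally to an enhanced potential $\Xi$.

We define $\Xi$, and the associated $H=H_\xi$, for every distribution $\xi$ such that $(X_n,Y_n)$ converges. The explicit formulas show that this set of distributions is invariant under isometries and under shifts by $C_c^\infty$, and they give the following properties.
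\begin{itemize}
\item[(N1)] $\Xi$ is equivariant, and its restriction to a set depends only on the noise within distance $3$ of it.
\item[(N2)] For $\gamma\le1$, any ball $B$ and any $j\ge1$, we have $\IE\|\Xi\|_B^j\le C_{B,j}\gamma^j$ and $\IE\,\fc(B)^j\le C_{B,j}$. These moments are finite for every $\gamma$. Here we use that $X$ is Gaussian.
\item[(N3)] For real $W\in C_c^\infty$, we have $H_{\xi+W/\gamma}=H_\xi+W$.
\end{itemize}

Outside an event of very small probability, the noise is a small enhanced potential plus an $L^2$ function. This use of Gaussian concentration \cite{Bor} is familiar in the theory of rough paths \cite{FO}.

\begin{lemma}\label{tame}
Let $R,\delta,M>0$. For $\gamma$ small enough, there is an event of probability at least $1-2e^{-M^2/4\gamma^2}$, depending only on the noise in $B_o(R+3)$, on which $H=H^0+W$ with $\|W\|\le M$ and $H^0$ associated to an enhanced potential with $\|\Xi^0\|_{B_o(R)}\le\delta$.\end{lemma}

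\begin{proof}
By (N2), the event $\mathcal Q=\{\|\Xi\|_{B_o(R)}\le\delta\}$ has probability at least $\frac12$. Let $\mathcal W$ be the rational span of a real orthonormal basis of $L^2$ made of test functions, and let
$$
F(\xi)=\min\big(M/\gamma,\ \inf\{\|h\|:h\in\mathcal W,\ \xi-h\in\mathcal Q\}\big).
$$
We have $|F(\xi+h)-F(\xi)|\le\|h\|$ for $h\in\mathcal W$. The conditional expectation of $F$ given finitely many coordinates thus has a $1$-Lipschitz version. Gaussian concentration and martingale convergence give $\IE e^{\lambda(F-F')}\le e^{\lambda^2}$ for an independent copy $F'$. With $\lambda=M/2\gamma$, we get $\IP(F=0)\,\IP(F=M/\gamma)\le e^{-M^2/4\gamma^2}$. The event $\{F<M/\gamma\}$ has the required properties by (N1) and (N3).
\end{proof}

\subsection{Self-adjointness}\label{sec:sa}

We give $H$ its maximal domain $\{u\in L^2:Hu\in L^2\}$, and likewise for $L+\gamma\xi_n+c_n$. On a ball, the form \eqref{form} with domain $H_0^1$ is closed and bounded below, so it defines a self-adjoint Dirichlet operator.

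\begin{proposition}\label{sa}
Almost surely, $H$ is self-adjoint. For $z\notin\IR$, its resolvent $G=G(z)=(H-z)^{-1}$ is the strong limit of the Dirichlet resolvents on $B_o(n)$, and also of the resolvents of $L+\gamma\xi_n+c_n$.
\end{proposition}

\begin{proof}
The space $\ker(H-i)$ is closed by Lemma \ref{local}(i). Let $(u_n)$ be an orthonormal basis of it and $v_n=e^{-X}u_n$. Let $\theta_g=\theta_o\circ g^{-1}$ be a smooth partition of unity subordinate to $(B_g)$ and set
$$
J(g,h)=\sum_n\Im\int e^{2X}\bar v_n\nabla v_n\cdot(\theta_h\nabla\theta_g-\theta_g\nabla\theta_h).
$$
Lemma \ref{local}(ii), applied to the orthogonal projection on $\ker(H-i)$, bounds $\sum_n\|u_n\|^2_{L^2(B)}$ for any ball $B$. Together with (i) and (N2), this shows that $J(g,h)$ is integrable. It is independent of the basis, equivariant, antisymmetric and of finite range. Mass transport gives $\sum_h\IE J(o,h)=0$. Testing $(H-i)u_n=0$ against $\theta_o\bar v_n$ and taking imaginary parts, we find $\sum_hJ(o,h)=\sum_n\int\theta_o|u_n|^2$. Hence $\ker(H\mp i)=0$ almost surely.

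For $z=\pm i$ and $f\in L^2$, the Dirichlet resolvents applied to $f$ are bounded in $L^2$. By Lemma \ref{local}(i), their weak limit points solve $(H-z)u=f$. Thus $H\mp i$ are bijective and their inverses are the weak limits of the Dirichlet resolvents. These inverses are adjoint to each other, so $H$ is self-adjoint. The same holds for $L+\gamma\xi_n+c_n$. The argument with weak limit points now applies to any $z\notin\IR$ and to both approximations. The convergence is strong because $\Im z\,\|Gf\|^2=\Im\langle f,Gf\rangle$.
\end{proof}

\subsection{Averaging over the noise}\label{sec:av}

From now on, a cutoff is a function $\chi\in C_c^\infty(\IH,[0,1])$ such that $O=\{\chi>0\}$ is a ball centred at $o$. For $\Im z>0$, set $A=A(z)=\chi G(z)\chi$ on $L^2(O)$. It is compact by Lemma \ref{local} and $\Im A>0$. Let $G_t$ and $A_t$ be the corresponding operators for $H_t=H-t\chi^2$. The resolvent identity gives
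\begin{equation}\label{bs}
(1-tA)\chi G_t=\chi G,\qquad A_t=(1-tA)^{-1}A=(A^{-1}-t)^{-1}.
\end{equation}
We use three classical results.
\begin{itemize}
\item[(A1)] For Hilbert--Schmidt operators $M_1,M_2$ and $\lambda>0$, the set of real $t$ with $\|M_1A_tM_2\|_\HS>\lambda$ has measure at most $C\lambda^{-1}\|M_1\|_\HS\|M_2\|_\HS$, with $C$ absolute. This is the weak $L^1$ bound of \cite{AENSS} for the maximally dissipative operator $-A^{-1}$.
\item[(A2)] If $\mathcal N\subset\IR$ is a null set, then $\one_{\mathcal N}(H_t)\chi=0$ for almost every $t$. This is spectral averaging \cite{CH}.
\item[(A3)] The limit $A(E+i0)$ exists in norm for almost every $E$. Indeed, $\chi\one_I(H)$ is Hilbert--Schmidt for bounded $I$ by Lemma \ref{local}, and $S(H-z)^{-1}S^*$ has boundary values in norm almost everywhere when $S$ is Hilbert--Schmidt \cite[Section 6.1]{Ya}.
\end{itemize}
By (N3) and the Cameron--Martin theorem, the laws of $H$ and $H_t$ are equivalent. Thus a property that holds for $H_t$ for almost every $(\xi,t)$ holds almost surely for $H$.

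\begin{proposition}\label{spec}
Almost surely, the spectrum of $H$ is $\IR$.
\end{proposition}

\begin{proof}
The spectrum is deterministic by ergodicity. An open gap would almost surely be a gap of $H_t$ for all rational $t$, hence for all real $t$. For $E$ in the gap, $A(E)$ is compact and self-adjoint. It is injective because $H$ is local. It therefore has a nonzero eigenvalue $1/t$ with an eigenvector $w$. Then $G(E)\chi w$ is an eigenfunction of $H_t$ with eigenvalue $E$, a contradiction.
\end{proof}

The following decoupling estimate is proved in Appendix \ref{app:dec}. We write $\fw_g=\fc(B_g(10\rho))^{3m}\ge1$, with $m$ as in Lemma \ref{local}.

\begin{proposition}\label{dec}
Let $s\in(0,1)$. There is $\vartheta=\vartheta(s)>0$ such that for all $r,E_*>0$ the following holds with a constant $C=C(s,r,E_*)$. Let $\gamma\le1$, $\Re z\le E_*$ and $\Im z>0$. For any bounded deterministic operator $J$ and any event $\mathcal A$ depending only on the noise in $B_o(r)$,
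$$
\IE\big[\one_{\mathcal A}\fw_o\|\one_oGJ\|^s\big]\le\frac C\gamma\,\IP(\mathcal A)^\vartheta\sum_{|h|\le C}\Big(\IE\big[\fw_h\|\one_hGJ\|^s\big]+\|\one_hJ\|^s\Big).
$$
Moreover $\IE\|\one_gG\one_h\|^s\le C\gamma^{-s}$ for $|g|,|h|\le r$.
\end{proposition}

\subsection{Localisation at negative energies}\label{sec:loc}

We combine fractional moments \cite{Ai,AENSS} with the argument of Simon and Wolff \cite{SW,CH}.

\begin{theorem}\label{pp}
Let $E_1>0$. There is $\alpha>0$ such that for $\gamma$ small enough, almost surely, the spectrum of $H$ in $I=(-\infty,-E_1]$ is pure point and the corresponding eigenfunctions satisfy $\sum_ge^{\alpha|g|}\|\psi\|_g<\infty$.
\end{theorem}

\begin{proof}
Take $\sigma$ as in Proposition \ref{neg}, $s<1$ with $s\sigma>1$, and $\alpha=(s\sigma-1)/2$. For a cutoff $\chi$, $\Re z\in I$ and $0<\Im z\le1$, the family $a_g=\IE[\fw_g\|\one_gG\chi\|^s]$ is bounded. On the event where $\|\Xi\|_{B_g(R)}\le\delta$ and $\fw_g\le2$, we use Proposition \ref{neg}. Its complement has probability $O(\gamma^j)$ for all $j$, and there we use Proposition \ref{dec}. Given $\eps'>0$, choosing $\eps$ and then $\gamma$ small independently of $\chi$ and $z$, we obtain
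$$
a_g\le\eps'\sum_he^{-s\sigma d(g,h)}a_h+C_\chi\one_{|g|\le C_\chi}.
$$
For $\eps'$ small, this kernel has norm at most $\frac12$ on $\ell^\infty$ and on $\ell^1(e^{\alpha|g|})$. Iterating, we find that $\sum_ge^{\alpha|g|}a_g$ is bounded uniformly in $z$. By the theorems of Fatou and Fubini, almost surely, almost every $E\in I$ satisfies
\begin{equation}\label{decay}
\liminf_{\eta\downarrow0}\sum_ge^{\alpha|g|}\|\one_gG(E+i\eta)\chi\|^s<\infty.
\end{equation}

Let $\mathcal S$ be the set of such $E$ which are not eigenvalues of $H$ and for which $A(E+i0)$ exists. For $E\in\mathcal S$, the norm $\|G(E+i\eta)\chi\|$ is monotone in $\eta$, hence bounded. By the spectral theorem, $G(E)\chi$ exists as a strong limit and $A(E+i0)$ is self-adjoint.

Fix a real $t$. If $1-tA(E+i0)$ is invertible, then $A_t(E+i0)$ exists and is self-adjoint. These energies carry no mass for the spectral measure of $H_t$ in a vector $\chi f$. Any other $E\in\mathcal S$ is an eigenvalue of $H_t$ as in Proposition \ref{spec}, so there are countably many. By (A2), these spectral measures are pure point in $I$ for almost every $t$. For such $t$, an eigenfunction of $H_t$ with eigenvalue in $I\setminus\mathcal S$ vanishes on $O$, hence everywhere. An eigenfunction with eigenvalue $E\in\mathcal S$ satisfies $\psi=tG(E)\chi^2\psi$, and it has the stated decay by \eqref{decay}. We conclude by equivalence of the laws and by letting $O$ exhaust $\IH$.
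\end{proof}

\subsection{Tail of the resolvent at positive energies}\label{sec:tail}

Fix $E_0>0$, take $\nu,p$ as in \eqref{nup} and set $s=p/2\in(\frac12,1)$. For $\Im z>0$, define
$$
N_g=\|\one_gG(z)\|,\qquad\bar N=\big(1+\IE N_o^s\big)^{1/s},\qquad U_g=N_g/\bar N.
$$
The field $(U_g)$ is bounded and equivariant, and $\IE U_o^s\le1$. The central estimate of this work doubles the exponent, uniformly as $\Im z\downarrow0$.

\begin{proposition}\label{tail}
For every $\Lambda>0$, there exist $C,\delta>0$ such that for $\gamma\le\delta$, $|z-E_0|\le\delta$ and $T=e^{\Lambda/\gamma^2}$,
$$
\IE\big[U_o^s\min(U_o,T)^s\big]\le C.
$$
\end{proposition}

\begin{proof}
Let $\Psi(t)=\min(t,\sqrt{Tt})$ and $\phi_g=\Psi(U_g)^p=U_g^s\min(U_g,T)^s$. The function $\Psi$ is increasing and subadditive, and
\begin{equation}\label{psi}
\min(\lambda,\sqrt\lambda)\Psi(t)\le\Psi(\lambda t)\le\max(\lambda,\sqrt\lambda)\Psi(t).
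\end{equation}

\emph{Step 1: transparent points.} Let $R_1,\delta_1$ be given by Proposition \ref{transp} with $j=8$ and $\eps=\eps_1\le1$. Call $g$ transparent if
$$
U_g\le\eps_1\sum_{d(g,h)\le R_1}k_8^\zeta(g,h)U_h+\delta_1^{-1}\qquad\text{for all }\zeta,
$$
and opaque otherwise. If $g$ is transparent, then $\Psi(U_g)\le\sum_h(\eps_1k_8^\zeta)^{1/2}\Psi(U_h)+\delta_1^{-1}$, with the same range of summation. Fix $\eps_1$ small in terms of the constant of Lemma \ref{schur} for $\beta=0$. We get
$$
\phi_g\le\sum_h\kappa^\zeta(g,h)\phi_h+C
$$
with a kernel satisfying \eqref{kappa}. Apply Proposition \ref{rh} with $\psi=C+\phi_o\one_{o\text{ opaque}}$. Since $\IE\sqrt{\phi_o}\le\IE U_o^s\le1$, this yields
\begin{equation}\label{step1}
\IE\phi_o\le C+4\,\IE\big[\phi_o\one_{o\text{ opaque}}\big].
\end{equation}

\emph{Step 2: opaque points created by an $L^2$ potential.} Fix $M$ such that $\vartheta M^2/4\ge\Lambda+1$. There is an integer $n_0\ge1$, depending only on $M,R_1,\delta_1$, such that whenever $\|W\|\le M$, at most $n_0$ points $h$ satisfy $\|W\|_{L^2(B_h(R_1))}>\delta_1$. Let $R_2,\delta_2$ be given by Proposition \ref{rad} for this $M$ and $\eps=1/(32n_0)$. We assume $|z-E_0|\le\min(\delta_1,\delta_2)$.

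Call $o$ tame on the event of Lemma \ref{tame} with parameters $R_1+2R_2$, $\min(\delta_1,\delta_2)$ and $M$, and define tameness of $g$ by translation. A tame point $g$ has two properties. First, at most $n_0$ points within distance $2R_2$ of $g$ are opaque. This follows from Proposition \ref{transp} applied to $u=Gf$, taking the supremum over $\|f\|=1$ and using $\bar N\ge1$. Second,
\begin{equation}\label{spread}
\phi_g\le\frac1{8n_0}\sum_{d(g,h)\le R_2}\phi_h+(2/\delta_2)^p.
\end{equation}
This is clear if $N_g\le2/\delta_2$. Otherwise choose $f$ with $\|f\|=1$ and $\|Gf\|_g\ge N_g/2$, and apply Proposition \ref{rad} to $u=Gf/\|Gf\|_g$. We have $U_h\ge\frac12\|u\|_hU_g$, so \eqref{psi} gives $\phi_h\ge\frac14\min(\|u\|_h^p,\|u\|_h^{p/2})\phi_g$. Summing over $h$ proves \eqref{spread}.

By the first property, at most $n_0$ points $g$ with $|g|\le R_2$ are both tame and opaque. Mass transport and \eqref{spread} thus give
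\begin{equation}\label{step2}
\IE\big[\phi_o\one_{o\text{ tame and opaque}}\big]\le\frac1{8n_0}\IE\Big[\phi_o\sum_{|g|\le R_2}\one_{g\text{ tame and opaque}}\Big]+C\le\frac18\IE\phi_o+C.
\end{equation}

\emph{Step 3: the remaining points.} Apply Proposition \ref{dec} with $J=\mathrm{Id}$ and $\mathcal A=\{\fw_o>2\}$, whose probability is $O(\gamma^j)$ for all $j$. For $\gamma$ small, the finite quantity $a=\IE[\fw_oN_o^s]$ satisfies $a\le2\IE N_o^s+\frac12(a+1)$, so $a\le4\bar N^s$. A second application of Proposition \ref{dec}, with Lemma \ref{tame} and $\phi_o\le T^sU_o^s$, gives
\begin{equation}\label{step3}
\IE\big[\phi_o\one_{o\text{ not tame}}\big]\le CT^s\gamma^{-1}e^{-\vartheta M^2/4\gamma^2}\le C.
\end{equation}
Inserting \eqref{step2} and \eqref{step3} in \eqref{step1}, we get $\IE\phi_o\le C+\frac12\IE\phi_o$. Since $\phi_o$ is bounded, the proof is complete.
\end{proof}

\begin{corollary}\label{typ}
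There is $c>0$ such that $\IP(U_o\ge c)\ge c$ for $\gamma$ and $|z-E_0|$ small enough.
\end{corollary}

\begin{proof}
If $\IE N_o^s\ge1$, then $\IE U_o^s\ge\frac12$. Proposition \ref{tail} with $\Lambda=1$ gives $\IE[U_o^s\one_{U_o>t}]\le C\min(t,T)^{-s}\le\frac14$ for a fixed large $t$ and $\gamma$ small, and the claim follows.

If $\IE N_o^s<1$, then $\bar N\le4$. There is $c'>0$ such that $N_o\ge c'$ whenever $\|\Xi\|_{B_o}$ and $|z-E_0|$ are at most $c'$. Indeed, we would otherwise have solutions of $(H_n-z_n)u_n=1$ in $B_o$ that tend to $0$, which Lemma \ref{comp} forbids. We conclude with (N2).
\end{proof}

\subsection{Absolutely continuous spectrum}\label{sec:ac}

We now show that a real Green function would produce a tail heavier than Proposition \ref{tail} allows.

\begin{proposition}\label{res}
Let $E_0>0$ and let $\chi$ be a cutoff equal to $1$ on $B_o$. For $\gamma$ and $|E-E_0|$ small enough, $\|\Im A(E+i\eta)\|$ does not tend to $0$ in probability as $\eta\downarrow0$.
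\end{proposition}

\begin{proof}
Let $O'\Supset O$ be a concentric ball, covered by the $B_h$ with $h$ in a finite set $F$, and set $\Sigma=\sum_{h\in F}U_h$. Let $c$ be given by Corollary \ref{typ}. Since $\IE\Sigma^s\le|F|$, there is $C_1$ such that $\IP(\Sigma>C_1)\le c/4$.

\emph{Step 1: a deterministic statement.} There is $\delta_0>0$ with the following property. Assume that $\|\Xi\|_{O'}$, $|z-E_0|$ and $\|\Im A\|$ are at most $\delta_0$, and let $u$ satisfy
$$
\|(H-z)u\|\le1,\qquad\|u\|_{L^2(O')}\le C_1,\qquad\|\chi u\|\ge c/2.
$$
Then the projection of $\chi u$ on the spectral subspace $\{|\Re A|\ge\delta_0\}$ has norm at least $c/4$.

If not, take counterexamples with $\delta_0=1/n$, and let $w_n$ be the complementary projection of $\chi u_n$. Then $c/4\le\|w_n\|\le C_1$ and $\|A_nw_n\|\to0$. The functions $G_n\chi w_n$ thus tend to $0$ in $L^2_\loc(O)$, and they solve the equation with right-hand side $\chi w_n$. By Lemma \ref{comp}, $w_n\rightharpoonup0$. By the same lemma in $O'$, the sequence $(\chi u_n)$ is precompact. Hence $\|w_n\|^2=\langle w_n,\chi u_n\rangle\to0$, a contradiction.

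\emph{Step 2: creating a resonance.} Let $T=e^{\Lambda/\gamma^2}$ with $\Lambda\ge1$ to be chosen, and suppose that $\|\Im A(E+i\eta)\|\to0$ in probability. Let $\mathcal E$ be the event
$$
U_o\ge c,\quad\Sigma\le C_1,\quad\|\Xi\|_{O'}\le\delta_0,\quad\|A\|_\HS\le\gamma^{-3},\quad|\xi(\chi^2)|\le\gamma^{-1},\quad\|\Im A\|\le T^{-2}.
$$
By the last bound of Proposition \ref{dec}, Lemma \ref{local}(ii) and (N2), the fourth condition holds with probability tending to $1$ as $\gamma\to0$, uniformly in $z$. Therefore $\IP(\mathcal E)\ge c/2$ for $\gamma$ small and then $\eta$ small.

On $\mathcal E$, choose $f$ with $\|f\|=1$ such that $u=Gf/\bar N$ satisfies $\|u\|_o\ge c/2$. Step 1 applies to $u$. The operator $\Re A$ has at most $\delta_0^{-2}\gamma^{-6}$ eigenvalues of modulus at least $\delta_0$. For $\gamma$ small, there is thus a unit eigenvector $w$, with eigenvalue $\mu$, such that
$$
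\delta_0\le|\mu|\le\gamma^{-3},\qquad|\langle w,\chi u\rangle|\ge\gamma^4.
$$
Let $u_t=G_tf/\bar N$. By \eqref{bs} we have $(1-tA)\chi u_t=\chi u$, so
$$
\gamma^4\le\big(|1-t\mu|+|t|T^{-2}\big)\|\chi u_t\|.
$$
For $|t-1/\mu|\le\gamma^8/T$ and $\gamma$ small, this gives $\Sigma(\xi-t\chi^2/\gamma)\ge\|\chi u_t\|\ge T$. These $t$ lie in $[-t_0,t_0]$ with $t_0=1+1/\delta_0$. Consequently
$$
\int_{-t_0}^{t_0}\IP\big(\mathcal E\cap\{\Sigma(\xi-t\chi^2/\gamma)\ge T\}\big)\drm t\ge\frac{c\gamma^8}T.
$$

\emph{Step 3: the contradiction.} With $h=t\chi^2/\gamma$, the Cameron--Martin formula reads
$$
\IP(\Sigma\ge T)=\IE\big[\one_{\Sigma(\xi-h)\ge T}\,e^{\xi(h)-\|h\|^2/2}\big].
$$
On $\mathcal E$ and for $|t|\le t_0$, the exponential is at least $e^{-C/\gamma^2}$. Averaging over $t$, we obtain
$$
\IP(\Sigma\ge T)\ge e^{-C_0/\gamma^2}T^{-1},
$$
where $C_0$ depends only on $c,\delta_0,\chi$ and not on $\Lambda$. On the other hand, Proposition \ref{tail} gives
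$$
\IP(\Sigma\ge T)\le|F|\,\IP(U_o\ge T/|F|)\le C_\Lambda T^{-p}.
$$
With $\Lambda=(C_0+1)/(p-1)$ we get $e^{1/\gamma^2}\le C_\Lambda$, which is false for $\gamma$ small.
\end{proof}

For discrete models, a nonzero imaginary part excludes singular spectrum by the theory of rank one perturbations \cite{SW,JL}. In the continuum, $\Im A$ has a kernel and we need the following lemma, proved in Appendix \ref{app:gr}.

\begin{lemma}\label{gr}
Let $E\in\IR$. Assume that for every cutoff, almost surely, $A(E+i0)$ exists and $\Im A(E+i0)\ne0$. Then for every cutoff, almost surely, $A(E+i0)$ has no nonzero real eigenvalue.
\end{lemma}

\begin{theorem}\label{ac}
Let $0<E_1<E_2$. For $\gamma$ small enough, the spectrum of $H$ in $I=[E_1,E_2]$ is almost surely purely absolutely continuous.
\end{theorem}

\begin{proof}
By compactness of $I$, the conclusion of Proposition \ref{res} holds for all $E\in I$ when $\gamma$ is small. By (A3) and Fubini's theorem, for almost every $E$, almost surely, $G(E+i0)$ exists as a norm limit between any two balls. Fix such an $E\in I$. The event $\{\Im G(E+i0)=0\}$ is $\Gamma$-invariant. Its probability is not $1$ by Proposition \ref{res}, so it is $0$.

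For compactly supported $f$, the function $\varphi=\Im G(E+i0)f$ solves $(H-E)\varphi=0$ in $\IH$. Suppose that $\Im A(E+i0)=0$ for some cutoff. The Cauchy--Schwarz inequality for the nonnegative form $\Im G(E+i0)$ shows that every such $\varphi$ vanishes on $O$, hence everywhere by Lemma \ref{local}(iii). This has probability $0$, so the hypothesis of Lemma \ref{gr} holds.

Fix a cutoff. Almost surely, the set $\mathcal S$ of $E\in I$ where $A(E+i0)$ exists and has no nonzero real eigenvalue has full measure. By \eqref{bs}, $A_t(E+i0)$ exists for all $E\in\mathcal S$ and all real $t$. The singular part of a positive measure is carried by the points where the imaginary part of its Stieltjes transform tends to infinity. Hence the spectral measure of $H_t$ in any vector $\chi f$ is absolutely continuous on $\mathcal S$. By (A2), it vanishes on $I\setminus\mathcal S$ for almost every $t$. We conclude by equivalence of the laws and by letting $O$ exhaust $\IH$.
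\end{proof}

\appendix

\section{Decoupling}\label{app:dec}

We prove Proposition \ref{dec} by adapting the resampling method of \cite{AENSS}. The constants of Lemma \ref{local} are unbounded random variables, and the weights $\fw_h$ are there to absorb them. Set $\ell=20\rho$ and assume without loss of generality that $r\ge\ell$. Let $\chi$ be a cutoff equal to $1$ on $B_o(r+3\ell)$. Let $\theta$ be smooth with values in $[0,1]$, equal to $0$ on $B_o(r+\ell)$ and to $1$ outside $B_o(r+\ell+1)$. Implicit constants and ranges of summation depend on $s,r,E_*$.

\medskip\noindent\emph{Resampling.} Let $\mathcal H=L^2(B_o(r))+\IR\chi^2$. Let $\xi'$ be obtained from $\xi$ by replacing its component $\xi_{\mathcal H}$ with an independent copy. Primes refer to the white noise $\xi'$, which is independent of $\xi_{\mathcal H}$. Outside $B_o(r)$ we have $\gamma\xi=\gamma\xi'+\tau\chi^2$ with $\tau=\tau_1-\tau_2$. Here $\tau_1$ and $\tau_2$ are centred Gaussian variables of bounded variance, which are functions of $\xi_{\mathcal H}$ and of its copy respectively. By (N1) and (N3),
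\begin{equation}\label{agree}
H=H'+\tau\chi^2\qquad\text{outside }B_o(r+3).
\end{equation}
We also use the orthogonal decomposition $\xi=\xi^\perp-t\chi^2/\gamma$, so that $H=H^\perp-t\chi^2$. The Gaussian variable $t$ is a function of $\xi_{\mathcal H}$, it is independent of $(\xi^\perp,\xi')$, and its density is $O(1/\gamma)$.

\medskip\noindent\emph{Comparison of the resolvents.} Let $\varphi\in L^2(B_o)$ and $f\in L^2$. Set $w=G\varphi=e^Xv$ and $u'=G'f=e^X\tilde v$. Test the equation of $u'$ against $\theta v$ and that of $w$ against $\theta\tilde v$, and subtract using \eqref{agree}. This is legitimate for the Dirichlet resolvents, and it passes to the limit by Proposition \ref{sa} and Lemma \ref{local}(i). We obtain
$$
\int\varphi\,Gf=\int wf=\int(1-\theta)wf-\tau\int\theta\chi^2wu'+\int e^{2X}(v\nabla\tilde v-\tilde v\nabla v)\cdot\nabla\theta.
$$
The last integrand is unchanged if $X$ is replaced by $X'$ in its definition, since $X-X'$ is smooth there. Cover the support of $\nabla\theta$ by balls $B_g$. On each $B_g(2\rho)$, apply Lemma \ref{local}(i) to $(H'-z)u'=f$ and to $(H'+\tau-z)w=0$. Write
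$$
\fc'_h=\fc'(B_h(10\rho)),\qquad D_h=\|\one_hG'J\|+\|\one_hJ\|,\qquad S=\chi\theta G'J.
$$
Taking $f$ in the range of $J$, we get
\begin{equation}\label{geo}
\|\one_oGJ\|\lesssim\sum_l\|\one_oG\one_l\|\|\one_lJ\|+|\tau|\|\one_oG\chi S\|+(1+|\tau|)^m\sum_{h,l}\|\one_oG\one_l\|(\fc'_h)^{2m}D_h.
\end{equation}
In the first sum, $B_l$ meets the support of $1-\theta$. In the last one, $h$ and $l$ are within distance $4\rho$ of the support of $\nabla\theta$ and $d(h,l)\le6\rho$. In all cases $\chi=1$ on $B_l(2\rho)$. Lemma \ref{local}(ii) gives $\|S\|_\HS\lesssim\sum_h(\fc'_h)^mD_h$.

\medskip\noindent\emph{Averaging over $t$.} Let $\widetilde G=(H^\perp-i\chi^2-z)^{-1}$, which does not depend on $t$. Taking imaginary parts shows that $\|\chi\widetilde G\chi\|\le1$. Set $M_l=\one_l\widetilde G\chi$, with transpose $M_l^{\mathsf T}=\chi\widetilde G\one_l$. With $A=\chi G\chi$, the resolvent identity gives
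\begin{equation}\label{expand}
\begin{aligned}
\one_gG\chi&=M_g+(t-i)M_gA,\\
\one_gG\one_l&=\one_g\widetilde G\one_l+(t-i)M_gM_l^{\mathsf T}+(t-i)^2M_gAM_l^{\mathsf T}.
\end{aligned}
\end{equation}
On $B_l(2\rho)$ we have $(H+t-i-z)\widetilde G\chi=\chi$. By Lemma \ref{local}(ii), $\|M_l\|_\HS\lesssim\fw_l(1+|t|)^m$. For the pairs $(h,l)$ of the last sum in \eqref{geo}, we use \eqref{agree} and get instead $\|M_l\|_\HS\lesssim(\fc'_h)^m(1+|t|+|\tau|)^m$.

Let $\mathcal Z$ be $1$ plus the sum of the finitely many ratios
$$
\frac{\|M_gAM_l^{\mathsf T}\|}{\|M_g\|_\HS\|M_l\|_\HS},\qquad\frac{\|M_oAS\|}{\|M_o\|_\HS\|S\|_\HS},
$$
with the convention $0/0=0$. The operators $M_l$ and $S$ are functions of $(\xi^\perp,\xi')$. By (A1) for $H^\perp$, we have $\IP(\mathcal Z>\lambda\,|\,\xi^\perp,\xi')\lesssim1/(\gamma\lambda)$. Hence $\IE[\mathcal Z^{s'}|\,\xi']\lesssim\gamma^{-s'}$ for $s'=(1+s)/2$. The bound on $\IE\|\one_gG\one_h\|^s$ follows from \eqref{expand}, (N2) and H\"older's inequality.

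\medskip\noindent\emph{Conclusion.} Let $\mathcal D=\{|\tau_2|\le C\}$, with $C$ such that $\IP(\mathcal D)\ge\frac12$. This event is a function of $\xi'$ and is independent of $\xi$. On $\mathcal D$, \eqref{geo} and \eqref{expand} give
$$
\|\one_oGJ\|\lesssim\mathcal Z\mathcal P\sum_h\Big(\fw'_h\|\one_hG'J\|+(\fw_h+\fw'_h)\|\one_hJ\|\Big),\qquad\mathcal P=\fw_o(1+|t|+|\tau_1|)^{3m+2}.
$$
Raise this to the power $s$, multiply by $\one_{\mathcal D}\one_{\mathcal A}\fw_o$ and take expectations. The event $\mathcal A$ and the variables $\fw_o$ and $\mathcal P$ are functions of $\xi_{\mathcal H}$, hence independent of $\xi'$, and all the moments of $\fw_o$ and $\mathcal P$ are bounded. H\"older's inequality gives
$$
\IE\big[\one_{\mathcal A}\fw_o\mathcal P^s\mathcal Z^s\,\big|\,\xi'\big]\lesssim\gamma^{-s}\IP(\mathcal A)^\vartheta,\qquad\vartheta=\frac12\Big(1-\frac s{s'}\Big).
$$
Since $\xi'$ has the law of $\xi$, this bounds the terms containing $G'$ as required. For the terms containing $\|\one_hJ\|$, we use H\"older's inequality without conditioning. The expectation on the left-hand side is $\IP(\mathcal D)\,\IE[\one_{\mathcal A}\fw_o\|\one_oGJ\|^s]$, and the proof is complete.\qed

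\section{Real eigenvalues of the boundary value}\label{app:gr}

We prove Lemma \ref{gr} by a version of Fermi's golden rule. Let $\mathsf G=\one_OG(E+i0)\one_O$, acting on $L^2(O)$. It is compact and symmetric for the bilinear pairing $\int_Ouv$. Its imaginary part is real, nonnegative and nonzero. For $V$ real and bounded, set $\mathcal V(V)=\ker(1+\mathsf GV)$. We have to show that almost surely $\mathcal V(-t\chi^2)=0$ for all real $t$.

If $\psi\in\mathcal V(V)$, then $\langle V\psi,\mathsf GV\psi\rangle=-\int V|\psi|^2$ is real, so
\begin{equation}\label{dark}
(\Im\mathsf G)V\psi=0.
\end{equation}
In particular, $\mathcal V(V)$ is stable under complex conjugation. Suppose that $W\in C_c^\infty(O)$ and that the boundary value $\mathsf G_W$ for $H+W$ also exists. The resolvent identity shows that $1+\mathsf GW$ is invertible and that $1+\mathsf G(W+V)=(1+\mathsf GW)(1+\mathsf G_WV)$. The space $\mathcal V(V)$ for the noise $\xi+W/\gamma$ is therefore the space $\mathcal V(W+V)$ for $\xi$.

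For an open interval $I$ with rational endpoints and an integer $k\ge1$, let $\mathcal B_{I,k}$ be the event that $\mathsf G$ exists and $\dim\mathcal V(-t\chi^2)=k$ for some $t\in I$. Fix a countable dense set of real functions $W\in C_c^\infty(O)$. Condition on the component of $\xi$ orthogonal to $W$ and use the Lebesgue density theorem. For almost every $\xi\in\mathcal B_{I,k}$, there are arbitrarily small $r\ne0$ with $\xi+rW/\gamma\in\mathcal B_{I,k}$. Fix $\xi$ outside the corresponding null sets for all $I,k,W$.

Suppose that $\mathcal V_0=\mathcal V(V_0)$ has dimension $k\ge1$ for some $V_0=-t_0\chi^2$. For each $W$, there are then $0\ne r_n\to0$ and $t_n\to t_0$ such that $V_n=r_nW-t_n\chi^2$ satisfies $\dim\mathcal V(V_n)=k$. Since $\mathsf G$ is compact, orthonormal bases of $\mathcal V(V_n)$ converge along a subsequence to an orthonormal basis of $\mathcal V_0$. A fixed nonzero $\psi\in\mathcal V_0$ is thus the limit of vectors $\psi_n\in\mathcal V(V_n)$.

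Choose $\varphi\ne0$ in the range of $\Im\mathsf G$. By \eqref{dark}, it annihilates $V_0\mathcal V_0$, which is the kernel of the transpose of $1+\mathsf GV_0$. The Fredholm alternative gives a solution of $(1+\mathsf GV_0)\varphi_0=\varphi$. Adding a multiple of $\bar\psi$, we can impose $\int\chi^2\varphi_0\psi=0$.

For $u=\bar\psi$ and for $u=\varphi_0$, the function $(1+\mathsf GV_0)u$ lies in the range of $\Im\mathsf G$. Using \eqref{dark} and $\mathsf GV_n\psi_n=-\psi_n$, we get
$$
0=\int V_n\psi_n\,(1+\mathsf GV_0)u=\int(V_n-V_0)u\psi_n=r_n\int Wu\psi_n-(t_n-t_0)\int\chi^2u\psi_n.
$$
The choice $u=\bar\psi$ shows that $(t_n-t_0)/r_n$ is bounded. The choice $u=\varphi_0$ then gives $\int W\varphi_0\psi=0$. This holds for a dense set of $W$, so $\varphi_0\psi=0$ in $O$.

Both $\varphi_0$ and $\psi$ solve $(H+V_0-E)u=0$ in $O$. Since $\psi$ is continuous and nonzero, $\varphi_0$ vanishes on an open set, and $\varphi_0=0$ by Lemma \ref{local}(iii). This contradicts $\varphi\ne0$.\qed

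\end{document}
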